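\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\uc}{\sqsubseteq_{\mathrm{uc}}}
\newcommand{\sa}{\sqsubseteq_{\mathrm{sa}}}
\newcommand{\fs}{\mathsf{s}}
\newcommand{\fu}{\mathsf{u}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cd}[2]{\langle #1,#2\rangle}

\title{Secure Reducibility of Two-Party Functions is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study unconditionally secure reductions between finite two-party randomized functions when either user may be malicious. An efficient test is known for whether every function reduces to a given one. We show that the general question, whether a given target reduces to a given resource, is undecidable. This holds for universally composable security and for standalone security. It holds even when the target is fixed to be a binary erasure channel, with erasure probabilities $2/3$ and $1/3$, whose output is seen by both users. It also holds for one fixed resource, when only the erasure probabilities of the target vary. The proof identifies, for a family of resources, the erasure channels that can be securely realized with the points of the greatest solution of a system of linear rules. Such systems can simulate counter machines.
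\end{abstract}

\section{Introduction}

Ever since Kilian~\cite{Kilian88} showed that oblivious transfer suffices for all of secure two-party computation, cryptographic resources have been compared by what can be built from them. Two users, Alice and Bob, share a noiseless link and may call a trusted implementation of a finite, possibly randomized, function $G$ as often as they wish. They want to evaluate another such function $F$. Either of them may deviate from the protocol, and neither is computationally bounded. If the security error can be made arbitrarily small, then $F$ is said to \emph{reduce} to $G$. The survey of Maji, Prabhakaran and Rosulek~\cite{MPR13} organizes the theory of this relation around three questions: which functions are trivial, which are complete, and, in general, which reduce to which. This paper concerns the third question.

Much is known about the first two. Two-party functions that have a universally composable (UC) protocol with no resource were characterized by Canetti, Kushilevitz and Lindell~\cite{CKL03} and Prabhakaran and Rosulek~\cite{PR08}. For standalone security and deterministic functions, the corresponding results are due to K\"unzler, M\"uller-Quade and Raub~\cite{KMR09} and Maji et al.~\cite{MPR09}. Kilian~\cite{Kilian91,Kilian00} characterized completeness for several classes of functions. Kraschewski, Maji, Prabhakaran and Sahai~\cite{KMPS14} finished this line of work with a polynomial-time completeness test for all finite randomized functions.

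Between the two extremes only partial results are available. There is an infinite hierarchy of intermediate functions under UC reductions~\cite{MPR09}. Maji, Ouppaphan, Prabhakaran and Rosulek~\cite{MOPR11} studied what reduces to coin tossing. The work closest to ours is that of Rosulek and Shirley~\cite{RS18}. For a wide class of deterministic targets and an incomplete deterministic resource, they showed that a deterministic or logarithmic-round UC reduction exists if and only if a single call to the resource suffices. They also gave examples where this criterion fails once their restrictions are dropped.

Decision procedures are known in two related settings. One is secure reduction between correlated sources without communication~\cite{KMN21,BMNP22}. The other is perfectly secure computation by honest-but-curious users in a prescribed number of rounds~\cite{BKMN22}. To our knowledge, it has remained open whether reducibility itself has an effective characterization.

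We show that it has none. In more detail, we prove the following.
\begin{itemize}
\item Reducibility against malicious users is undecidable, under both UC and standalone security. The target may be fixed to be a channel with two inputs and three outputs (Theorem~\ref{thm:main}, part~$(i)$). Alternatively, the resource may be fixed (Theorem~\ref{thm:main}, part~$(ii)$).

\item The result is insensitive to the details of the model. The positive instances have UC protocols with exponentially small error and no communication outside the calls. The negative instances have no protocol even when Bob is honest-but-curious, common randomness is free, and the number of rounds is unrestricted (Remark~\ref{rem:robust}).

\item For every finite system of linear rules on a short interval, we construct a resource whose power to realize erasure channels is governed by the greatest solution of the system (Theorem~\ref{thm:rules} and Corollary~\ref{cor:exact}). For instance, the realizable erasure probabilities in an interval can form a Cantor set (Example~\ref{ex:cantor}).
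\end{itemize}

Our converse single-letterizes approximate security constraints and then makes them exact by compactness. Data, Kurri, Ravi and Prabhakaran~\cite[Theorem~1]{DKRP20} used this technique for honest-but-curious users with i.i.d.\ inputs. Here the single letter is one call inside a long protocol, and we locate it by a frontier argument of the kind used in~\cite{MPR09,MOPR11}. Our protocol maintains a quantity that is a martingale whatever a cheating user does, a device that appears in the extractors of Beigi, Etesami and Gohari~\cite{BEG17}. That equations over sets of numbers can encode computation was shown by Je\.z and Okhotin~\cite{JO14}; we give a direct encoding suited to a bounded interval. The only external theorem needed for Theorem~\ref{thm:main} is the undecidability of halting for two-counter machines~\cite{Minsky67}.

Section~\ref{sec:model} sets up the model and Section~\ref{sec:results} states the results. The resource is constructed in Section~\ref{sec:resource}, and counter machines are encoded in Section~\ref{sec:counter}. Section~\ref{sec:discussion} lists some questions that remain. The appendices contain the achievability and converse proofs.

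\section{Problem Formulation and Definitions}\label{sec:model}

A \emph{finite function} is a conditional p.m.f.\ $F(z_1,z_2|x,y)$ on finite alphabets. Alice supplies $x$ and receives $z_1$, and Bob supplies $y$ and receives $z_2$. When a function is given to an algorithm, its probabilities are rational. We call $F$ a \emph{public channel} if Bob has no input and $z_1=z_2$, and we then write $F(z|x)$. All functions constructed in this paper are public channels.

In an \emph{ideal evaluation} of $F$, the users hand their inputs to a trusted party, which samples the outputs. A corrupt user sees its output first and then decides whether the honest user receives its output or the abort symbol $\bot$. It may also abort without supplying an input.

\begin{definition}
A \emph{protocol with resource $G$} consists of finitely many steps, carried out one after another. A step is either a message from one user to the other, taken from a finite alphabet, or an ideal evaluation of $G$, referred to as a \emph{call}. The users have private randomness. At the end each user produces an output, which may be $\bot$.
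\end{definition}

Distances between distributions are measured in total variation.

\begin{definition}
A protocol computes $F$ with \emph{standalone error} $\epsilon$ if the following hold.
\begin{enumerate}
\item If both users are honest, then for all inputs the pair of outputs is within $\epsilon$ of $F(\cdot,\cdot|x,y)$.
\item For every strategy of a corrupt user there is a simulator, taking the place of that user in one ideal evaluation of $F$, with the following property. For every input of the honest user, the joint law of the corrupt user's view and the honest user's output is within $\epsilon$ of the joint law of the simulated view and the honest user's ideal output.
\end{enumerate}
The protocol has \emph{UC error} $\epsilon$ if, moreover, each user has a single simulator that achieves this on-line, without rewinding, against every environment that chooses the honest input, plays the corrupt user, and sees the honest output~\cite{Canetti01}.
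\end{definition}

\begin{definition}
We write $F\sa G$ (resp., $F\uc G$) if for every $\epsilon>0$ some protocol with resource $G$ computes $F$ with standalone (resp., UC) error $\epsilon$.
\end{definition}

Clearly $F\uc G$ implies $F\sa G$. Allowing protocols of unbounded length that stop with probability one does not change these relations, since the users and the simulators can all abort after a large fixed number of steps.

Our targets form a one-parameter family. Throughout, $p_0=1/3$ and $p_1=2/3$.

\begin{definition}
For $s\in[0,3/2]$, the public channel $E_s$ takes an input $x\in\{0,1\}$. It outputs $x$ with probability $sp_x$, and the erasure symbol $e$ otherwise.
\end{definition}

It is convenient to also describe $E_s$ by the ratio of its two erasure probabilities. Define
\begin{equation}\label{eq:us}
\fu(s)=\frac{1-p_1s}{1-p_0s},\qquad \fs(u)=\frac{3(1-u)}{2-u}.
\end{equation}
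The map $\fu$ is a decreasing bijection from $[0,3/2]$ to $[0,1]$ with inverse $\fs$, and $\fu(1)=1/2$. We work in the intervals
\[
J=[0.5,\,0.501],\qquad I=[0.5005,\,0.501].
\]
On $J$ we have $0.998\le \fs\le 1$ and $1\le|\fs'|\le 2$.

\section{Undecidability and Feasibility}\label{sec:results}

A \emph{two-counter machine} is a finite list of labelled instructions, one of them initial, acting on two non-negative integers. An instruction does one of three things:
\begin{itemize}
\item it increments a counter and jumps to a given label;
\item it tests a counter, jumps to one label if the counter is zero, and otherwise decrements the counter and jumps to another label;
\item it halts.
\end{itemize}
There is a two-counter machine for which it is undecidable, given $n$, whether the machine halts when started with counters $(n,0)$~\cite[Ch.~14]{Minsky67}. Hence it is also undecidable whether a given machine halts when started with counters $(0,0)$.

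\begin{theorem}\label{thm:main}
(i) From a two-counter machine $M$ one can compute a public channel $G_M$ with the following property. If $M$ runs forever from counters $(0,0)$, then $E_1\uc G_M$. If it halts, then $E_1\not\sa G_M$.

\noindent(ii) There are a public channel $G$ with rational probabilities and a computable sequence of rationals $s_n$ such that the sets $\{n:E_{s_n}\uc G\}$ and $\{n:E_{s_n}\sa G\}$ are equal and are not recursively enumerable.

In particular, both $\uc$ and $\sa$ are undecidable on finite functions.
\end{theorem}

\begin{remark}
Honest-but-curious users can compute any public channel with no resource at all: Alice samples the output and announces it. The difficulty in Theorem~\ref{thm:main} therefore comes from malicious behaviour.
\end{remark}

\begin{remark}
Feasibility results are often stated through a bounded number of auxiliary random variables, with bounded alphabets, that satisfy some Markov chains. If the bounds are computable, such a condition is a first-order sentence over the reals and can be decided~\cite{Tarski51}. Theorem~\ref{thm:main} rules out a characterization of this form for reducibility.
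\end{remark}

We derive Theorem~\ref{thm:main} from a description of the erasure channels that reduce to certain resources.

\begin{definition}
A \emph{rule} is a non-empty polytope $Q\subseteq J^4$ with rational vertices. For $q=(q_0,q_1,q_2,q_3)\in Q$, we call $q_0$ the \emph{head} and $q_1,q_2,q_3$ the \emph{premises}. A \emph{rule system} $\cR$ is a finite non-empty set of rules. A set $S\subseteq J$ is \emph{self-supporting} if every $u\in S$ is the head of some point, in some rule, whose three premises lie in $S$. We write $W(\cR)$ for the union of all self-supporting sets; it is itself self-supporting.
\end{definition}

\begin{theorem}\label{thm:rules}
From a rule system $\cR$ one can compute a public channel $G_{\cR}$ with rational probabilities such that the following hold for every $u\in J$.

\noindent(i) If $u$ is the least element of a self-supporting set that contains $I$, then $E_{\fs(u)}\uc G_{\cR}$. For every $n$, UC error $0.003^n$ is achieved with at most $n$ calls and no messages.

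\noindent(ii) If $E_{\fs(u)}\sa G_{\cR}$, then $u\in W(\cR)$.
\end{theorem}

\begin{proof}[Proof sketch of Theorem~\ref{thm:rules}]
The channel is defined in Section~\ref{sec:resource}, and the two parts are proved in full in Appendices~\ref{app:ach} and~\ref{app:conv}.

In the protocol, the users keep a public state $s$, which means that it remains to evaluate $E_s$. A call either ends the protocol or leads to a new state. Two identities make this secure. First, a likelihood-ratio identity ensures that a run ending in an erasure tells Bob nothing more than the erasure does. Second, if we assign the value $1/p_x$ to the output $x$ and the value $0$ to an erasure, then the state is a martingale under every input of Alice. The resource is built so that both identities can be met when the present state is the head of a rule and the next states are its premises, together with some states in $\fs(I)$.

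For the converse, we assign a non-negative defect to every node of an arbitrary protocol tree. The defect is small at the root of a secure protocol. A second-moment computation shows that the state stays essentially constant until a call is made that can expose the input $0$. Letting the error vanish, we obtain one call that satisfies both identities exactly and whose next states again have zero defect. The numerical values in the resource force this call to be an application of a rule.
\end{proof}

Let $Q_I=\{(u,u,u,u):u\in I\}$. For the systems that we use, the two parts of Theorem~\ref{thm:rules} match.

\begin{corollary}\label{cor:exact}
Let $Q_I\in\cR$, and let $u\in J$ be no larger than any premise of any point of any rule in $\cR$. Then
\[
E_{\fs(u)}\uc G_{\cR}\iff E_{\fs(u)}\sa G_{\cR}\iff u\in W(\cR).
\]
\end{corollary}
\begin{proof}
The set $W(\cR)\cap[u,1]$ is self-supporting and contains $I$. If $u\in W(\cR)$, then $u$ is its least element, so part~$(i)$ of Theorem~\ref{thm:rules} gives a UC reduction. A UC reduction is a standalone reduction, and part~$(ii)$ closes the cycle.
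\end{proof}

\begin{remark}\label{rem:robust}
The converse uses only correctness, privacy against a Bob who follows the protocol, and a bound on how far a malicious Alice can bias Bob's output. It remains valid if the users may toss public coins at any time. Thus Theorem~\ref{thm:main} applies to every notion of reduction lying between this weak one and UC reduction with exponentially small error.
\end{remark}

\section{The Resource}\label{sec:resource}

Fix a rule system $\cR$. Replacing a rule by finitely many rules with the same union does not change the self-supporting sets. After triangulating and subdividing, we may therefore assume that each rule $Q$ is the convex hull of five rational points $q^1,\dots,q^5$, not necessarily distinct, and has diameter at most $\Delta$ in the maximum norm. We use the constants
\[
\Delta=10^{-13},\qquad \sigma=10^{-8},\qquad \tau=10^{-4}.
\]

An input of $G_{\cR}$ is a pair $(Q,a)$, where $Q$ is a rule and $a=(v,m)$ is an \emph{action}, with
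\[
v\in\{1,\dots,6\},\qquad m=(m_1,\dots,m_6)\in\{5\cdot10^{-6},\ 2\cdot10^{-4}\}^6 .
\]
The action has \emph{type $0$} if $v\le5$ and \emph{type $1$} if $v=6$. The output is $(Q,w)$, where $w$ is drawn from the p.m.f.\ $P_a$ below. We suppress the dependence of $P_a$ on $Q$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
w & P_a(w)\text{ for type }0 & P_a(w)\text{ for type }1\\ \hline
o_0 & p_0r_a & 0\\
o_1 & 0 & p_1r_a\\
e_1 & 0.33/q^v_0 & 0.33\\
e_2 & \text{remaining mass} & \text{remaining mass}\\ \hline
d_k\quad(k=1,2,3) & \tau q^v_k/q^v_0 & \tau\\
c_i^+\quad(i\le5) & m_i+\sigma(1+\mathbf 1_{\{i=v\}}) & m_i\\
c_i^-\quad(i\le5) & m_i & m_i\\
c_6^+ & m_6 & m_6\\
c_6^- & m_6 & m_6+\sigma
\end{array}
\]
In the protocol, $o_x$ will reveal the input $x$, and $e_1,e_2$ will be erasures. The fifteen other symbols form the set $\cC$ of \emph{continuing} symbols. The symbol $d_k$ leads to the $k$th premise of the rule. The symbols $c_i^\pm$ serve to make all actions equally attractive to a cheating Alice.

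It remains to define $r_a$. Give the continuing symbols the reference states
\[
\bar s_{d_k}=\fs(q^1_k),\qquad \bar s_{c_i^+}=\fs(0.5009),\qquad \bar s_{c_i^-}=\fs(0.5006),
\]
and put
\begin{equation}\label{eq:ra}
r_a=\fs(q^1_0)-\sum_{w\in\cC}P_a(w)\,\bar s_w .
\end{equation}
All these numbers are rational and computable from $\cR$.

\begin{lemma}\label{lem:numbers}
Each $P_a$ is a p.m.f., and the following hold.
\begin{enumerate}
\item $P_a(\cC)\le0.003$ and $0.995\le r_a\le1$.
\item $P_a(w)>0$ for every $w\notin\{o_0,o_1\}$.
\item If $a$ has type $0$, then $P_a(e_1)\ge0.65$. If $a$ has type $1$, then $0.663\le P_a(o_1)\le2/3$, and the symbols other than $o_1$ and $e_1$ have total probability at most $0.007$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $P_a(\cC)\le 3(1.002)\tau+12(2\cdot10^{-4})+6\sigma<0.003$. The bounds on $r_a$ follow from~\eqref{eq:ra} and $\fs(J)\subseteq[0.998,1]$. For type $0$, we have $0.65\le P_a(e_1)\le0.66$, so $P_a(e_2)\ge1-\frac13-0.66-0.003>0$. For type $1$, we have $P_a(e_2)\ge1-\frac23-0.33-0.003>0$ and $P_a(o_1)\ge\frac23(0.995)>0.663$. The other claims can be read from the table.
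\end{proof}

\section{Rule Systems and Counter Machines}\label{sec:counter}

For an integer $K\ge1$, an index $k\in\{0,\dots,K\}$ and $y\in[0,3]$, let
\[
\cd{k}{y}=\frac12+\frac{4k+y}{8000(K+1)} .
\]
For fixed $k$ these points form an interval, which we call \emph{window} $k$. The windows are pairwise disjoint and lie in $J\setminus I$, and window $0$ is the lowest.

We write a rule as ``head $\leftarrow$ premises''. Its entries are rational affine functions of parameters that range over $[0,1]$, so the rule is a rational polytope. If only one premise is shown, it is repeated three times. The following example illustrates the notation.

\begin{example}\label{ex:cantor}
Take $K=1$, the rule $Q_I$, and the three rules
\[
\cd0y\leftarrow\cd1y,\qquad \cd1{y/3}\leftarrow\cd1y,\qquad \cd1{(y+2)/3}\leftarrow\cd1y .
\]
The largest $Y\subseteq[0,1]$ with $Y\subseteq \frac13Y\cup\frac13(Y+2)$ is the middle-thirds Cantor set. By Corollary~\ref{cor:exact}, for $y\in[0,1]$ the channel $E_{\fs(\cd0y)}$ reduces to $G_{\cR}$ exactly when $y$ belongs to that set.
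\end{example}

Now let $M$ be a two-counter machine with labels $2,\dots,K$, where $2$ is initial. We encode the configuration with label $\ell$ and counters $(i,j)$ by the point $\cd{\ell}{4^{-i}+2\cdot4^{-j}}$. The system $\cR_M$ contains $Q_I$ and the rules
\begin{align}
\cd0{1-\alpha}&\leftarrow\cd2{\alpha+2},\label{eq:start}\\
\cd11&\leftarrow\cd11,\qquad \cd1{\alpha/4}\leftarrow\cd1\alpha.\label{eq:power}
\end{align}
If instruction $\ell$ increments the first counter and jumps to $\ell'$, we add
\begin{equation}\label{eq:inc}
\cd\ell{\alpha+2\beta}\leftarrow\cd1\alpha,\ \cd1\beta,\ \cd{\ell'}{\alpha/4+2\beta}.
\end{equation}
If it tests the first counter, jumping to $\ell'$ on zero and to $\ell''$ after a decrement, we add
\begin{align}
\cd\ell{1+2\beta}&\leftarrow\cd11,\ \cd1\beta,\ \cd{\ell'}{1+2\beta},\label{eq:zero}\\
\cd\ell{\alpha/4+2\beta}&\leftarrow\cd1\alpha,\ \cd1\beta,\ \cd{\ell''}{\alpha+2\beta}.\label{eq:dec}
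\end{align}
Instructions on the second counter are treated in the same way, with $\beta$ divided by $4$ or set to $1$ in place of $\alpha$. A halting instruction has no rule.

\begin{lemma}\label{lem:counter}
For every $n\ge0$, the point $\cd0{1-4^{-n}}$ lies in $W(\cR_M)$ if and only if $M$ runs forever from counters $(n,0)$.
\end{lemma}
\begin{proof}
Write $W=W(\cR_M)$ and $T=\{0\}\cup\{4^{-i}:i\ge0\}$.

\underline{`If' part}: Take the point $\cd0{1-4^{-n}}$, the points $\cd1\alpha$ with $\alpha\in T$, and the codes of all configurations in the infinite run. By~\eqref{eq:start}--\eqref{eq:dec}, they form a self-supporting set.

\underline{`Only if' part}: Suppose that $\cd1\alpha\in W$. By~\eqref{eq:power}, either $\alpha=1$, or $4\alpha\le1$ and $\cd1{4\alpha}\in W$. Iterating shows that $\alpha\in T$. Note also that for $\alpha,\beta\in T$ the number $\alpha+2\beta$ determines $(\alpha,\beta)$. Indeed, $\alpha$ contributes at most one binary digit, at an even position, and $2\beta$ contributes at most one, at an odd position.

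Suppose that the code of the configuration $(\ell,i,j)$ lies in $W$. Then it is the head of a point of a rule for instruction $\ell$, with premises in $W$. In particular, $\ell$ does not halt. The first two premises force the parameters of this point to lie in $T$, so they are determined by $(i,j)$. Consider an instruction on the first counter; the second counter is handled in the same way. We have $\beta=4^{-j}$. In~\eqref{eq:inc} we must have $\alpha=4^{-i}$. Rule~\eqref{eq:zero} applies only if $i=0$. Rule~\eqref{eq:dec} applies only if $i\ge1$, and then $\alpha=4^{-(i-1)}$. In each case the third premise is the code of the next configuration, so that code lies in $W$.

If $\cd0{1-4^{-n}}\in W$, then by~\eqref{eq:start} the code of $(2,n,0)$ lies in $W$. By induction, the run from this configuration never halts.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Let $G_M=G_{\cR_M}$ and $s_n=\fs(\cd0{1-4^{-n}})$. No premise in $\cR_M$ lies in window $0$, so Corollary~\ref{cor:exact} applies to every point of that window. Together with Lemma~\ref{lem:counter}, it gives
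\[
E_{s_n}\uc G_M\iff E_{s_n}\sa G_M\iff M\text{ runs forever from }(n,0).
\]
Since $s_0=\fs(1/2)=1$, the case $n=0$ is part~$(i)$. For part~$(ii)$, fix a machine $M$ whose set of halting inputs $n$ is undecidable. That set is recursively enumerable, so its complement is not.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that no algorithm decides whether one finite two-party function securely reduces to another against malicious users. The completeness test of~\cite{KMPS14} therefore cannot be extended to the whole relation, and neither can the criterion of~\cite{RS18}. The obstruction is already present when only one user has an input and all outputs are public.

Both the target and the resource in our construction are randomized. We do not know whether reducibility between deterministic functions, with no restriction on the number of rounds, is decidable. Our resources also have very large alphabets, and we have not tried to reduce them. It would be interesting to find the smallest alphabets for which the problem is undecidable.

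Finally, one may fix the target and ask for an algorithm that takes the resource as input. Such an algorithm exists for oblivious transfer~\cite{KMPS14}, and none exists for $E_1$. Which targets have one remains open.

\appendices

\section{Proof of Theorem~\ref{thm:rules}: Achievability}\label{app:ach}

Let $\cL=\cC\cup\{e_1,e_2\}$ be the set of symbols other than $o_0$ and $o_1$. We first design a single step.

\begin{lemma}\label{lem:step}
Let $Q$ be a rule, $q\in Q$ and $s=\fs(q_0)$. There are states $(s_w)_{w\in\cL}$ with
\[
s_{e_1}=s_{e_2}=0,\qquad s_{d_k}=\fs(q_k),\qquad s_{c_i^\pm}\in\fs(I),
\]
and, for $x=0,1$, a mixture $P_x$ of the p.m.f.'s $P_a$ of type $x$, with the following two properties. First,
\begin{equation}\label{eq:mart}
r_a+\sum_{w\in\cL}P_a(w)s_w=s\qquad\text{for every action }a.
\end{equation}
Second, the numbers
\begin{equation}\label{eq:kappa}
\kappa(w)=P_x(w)\,\frac{1-p_xs_w}{1-p_xs},\qquad w\in\cL,
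\end{equation}
form a p.m.f.\ on $\cL$ that does not depend on $x$.
\end{lemma}

\begin{proof}
\emph{The states.} For $a=(v,m)$, the probability $P_a(d_k)$ depends only on $v$. Hence we may define
\[
b_v=\fs(q_0)-\fs(q^1_0)-\sum_{k=1}^3P_a(d_k)\bigl(\fs(q_k)-\fs(q^1_k)\bigr).
\]
Since $|\fs'|\le2$ on $J$, we have $|b_v|\le3\Delta$. Put
\[
\xi_v=\frac1\sigma\Bigl(b_v-\frac16\sum_{i=1}^5b_i\Bigr)\quad(v\le5),\qquad \xi_6=-\frac{b_6}{\sigma},\qquad s_{c_i^\pm}=\bar s_{c_i^\pm}\pm\xi_i .
\]
Then $|\xi_i|\le6\Delta/\sigma<10^{-4}$. Since $|\fs'|\ge1$ on $J$, the numbers $u_i^\pm=\fu(s_{c_i^\pm})$ satisfy
\[
u_i^-\in[0.5005,\,0.5007],\qquad u_i^+\in[0.5008,\,0.501].
\]
So they lie in $I$, and $g_i:=u_i^+-u_i^-$ lies in $[10^{-4},\,5\cdot10^{-4}]$.

The sum $\sum_{i=1}^6\bigl(P_a(c_i^+)-P_a(c_i^-)\bigr)\xi_i$ equals $\sigma(\xi_v+\sum_{i\le5}\xi_i)$ if $v\le5$, and $-\sigma\xi_6$ if $v=6$. In both cases it equals $b_v$. Therefore
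\[
\sum_{w\in\cC}P_a(w)(s_w-\bar s_w)=\fs(q_0)-\fs(q_0^1).
\]
Combining this with~\eqref{eq:ra} gives~\eqref{eq:mart}.

\emph{The mixtures.} Write $q=\sum_{v\le5}\lambda_vq^v$ as a convex combination, and let $\theta_v=\lambda_vq_0^v/q_0$. Then $\theta$ is a p.m.f. Define $m^0,m^1\in\mathbb R^6$ by
\begin{align*}
m^0_i&=\frac{\sigma u_i^-(1+\theta_i)}{g_i},& m_i^1&=\frac{\sigma q_0(1+\theta_i)}{g_i}\qquad(i\le5),\\
m^0_6&=\frac{\sigma u_6^+u_6^-}{q_0\,g_6},& m^1_6&=\frac{\sigma u_6^-}{g_6}.
\end{align*}
Each entry is $\sigma/g_i$ times a number in $[0.49,1.01]$, so it lies in $[5\cdot10^{-6},\,2\cdot10^{-4}]$. Hence $m^x$ is the mean of some distribution on the allowed vectors $m$.

To form $P_0$, draw $v$ from $\theta$ and, independently, draw $m$ with mean $m^0$. To form $P_1$, take $v=6$ and draw $m$ with mean $m^1$. We claim that
\begin{equation}\label{eq:ratio}
q_0P_0(w)=\fu(s_w)P_1(w)\qquad\text{for all }w\in\cL\setminus\{e_2\}.
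\end{equation}
For $e_1$ and $d_k$, this follows from $P_0(e_1)=0.33/q_0$ and $P_0(d_k)=\tau q_k/q_0$. For $c_i^\pm$ with $i\le5$, both sides equal $\sigma q_0u_i^\pm(1+\theta_i)/g_i$. For $c_6^\pm$, both sides equal $\sigma u_6^+u_6^-/g_6$.

Let $\kappa_x(w)$ denote the right-hand side of~\eqref{eq:kappa}. By~\eqref{eq:us}, equation~\eqref{eq:ratio} says that $\kappa_0(w)=\kappa_1(w)$ for $w\ne e_2$. For an action $a$ of type $x$, equation~\eqref{eq:mart} gives
\[
\sum_{w\in\cL}P_a(w)(1-p_xs_w)=(1-p_xr_a)-p_x(s-r_a)=1-p_xs .
\]
So $\kappa_0$ and $\kappa_1$ both sum to one. They must then agree at $e_2$ as well.
\end{proof}

\begin{proof}[\textbf{Proof of part $(i)$ of Theorem~\ref{thm:rules}}]
Let $S\supseteq I$ be self-supporting with least element $u$, and let $s^*=\fs(u)$. Every state in $\fs(S)$ lies in $(0,s^*]$. For each such state $s$, fix a rule $Q$ and a point $q\in Q$ with head $\fu(s)$ and premises in $S$, and apply Lemma~\ref{lem:step}. The resulting states $s_w$, $w\in\cC$, lie in $\fs(S)$ again.

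\emph{Protocol:} The users start in state $s^*$. In state $s$, Alice with input $x$ draws an action $a$ from the mixture that defines $P_x$, and calls $G_{\cR}$ with $(Q,a)$. If the call is aborted, or its output names a rule other than $Q$, an honest user outputs $\bot$. Otherwise let $w$ be the symbol received.
\begin{itemize}
\item If $w=o_0$ or $w=o_1$, the users output $0$ or $1$, respectively.
\item If $w\in\{e_1,e_2\}$, they output $e$.
\item If $w\in\cC$, they move to state $s_w$ and repeat.
\end{itemize}
If there is no output after $n$ calls, they output $\bot$.

\emph{Correctness:} First consider an honest run with no limit on the number of calls. By Lemma~\ref{lem:numbers}, it needs more than $n$ calls with probability at most $0.003^n$. By~\eqref{eq:kappa}, the probability of a transcript $w_1,\dots,w_N$ that ends in $e_1$ or $e_2$ telescopes to
\begin{equation}\label{eq:telescope}
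(1-p_xs^*)\prod_{j=1}^N\kappa^{(j)}(w_j),
\end{equation}
where $\kappa^{(j)}$ is the p.m.f.\ of the state before the $j$th call. The Markov chain driven by these p.m.f.'s stops with probability one, because $\kappa(e_1)\ge P_1(e_1)=0.33$ in every state. Summing~\eqref{eq:telescope} shows that the output is $e$ with probability $1-p_xs^*$. Otherwise the output is $x$. So the unlimited run computes $E_{s^*}$ exactly, and the limit of $n$ calls introduces error at most $0.003^n$.

\emph{Security against Bob:} In the unlimited run, the law of the transcript given the input $x$ and the output $z$ depends only on $z$. For $z=e$ this follows from~\eqref{eq:telescope}, and otherwise $z$ determines $x$. The simulator obtains $z$, samples a transcript from this law, and presents it one call at a time. It aborts if Bob aborts a call, or if $n$ calls do not exhaust the transcript. Otherwise it lets Alice receive $z$. This simulation is perfect.

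\emph{Security against Alice:} The simulator tracks the public state $s$. It also keeps a hidden flag, which is \emph{fresh} if it has not yet evaluated $E_{s^*}$, and \emph{spent} if it has done so and received $e$. If Alice submits an input with the wrong rule, the simulator samples the output of $G_{\cR}$ by itself, shows it, and aborts. If she submits an action $a$ of type $x$ with the right rule, it proceeds as follows.
\begin{enumerate}
\item If it is fresh, it makes one random choice. With probability $P_a(w)s_w/s$ it shows $w\in\cC$ and stays fresh. With probability $r_a/s$ it evaluates $E_{s^*}$ on input $x$. These probabilities sum to one by~\eqref{eq:mart}.
\item If this evaluation returns $x$, it shows $o_x$.
\item If this evaluation returns $e$, or if the simulator was already spent, it shows $w\in\cL$ with probability proportional to $P_a(w)(1-s_w/s^*)$, and is spent. These weights are non-negative because $s_w\le s^*$.
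\end{enumerate}
We claim that, given the environment's view so far, the simulator is fresh with probability $s/s^*$. This is true at the start. Assume that it is true before a call. Then $o_x$ is shown with probability
\[
\frac{s}{s^*}\cdot\frac{r_a}{s}\cdot s^*p_x=P_a(o_x).
\]
A symbol $w\in\cL$ is shown, with the flag left fresh, with probability $P_a(w)s_w/s^*$. The remaining probability is $\sum_{w\in\cL}P_a(w)(1-s_w/s^*)$, and this is the probability of reaching step~3. So each $w\in\cL$ is shown with total probability $P_a(w)$. Given $w$, the flag is fresh with probability $s_w/s^*$. This proves the claim, and shows that the simulated view has exactly the real distribution.

When $o_x$ is shown, the ideal evaluation has returned $x$. When $e_1$ or $e_2$ is shown, the simulator is spent, so the evaluation has returned $e$. The simulator aborts exactly when Bob would abort on the simulated transcript, and otherwise lets him receive his output. This simulation is also perfect. Both simulators work on-line, so the UC error is at most $0.003^n$.
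\end{proof}

\section{Proof of Theorem~\ref{thm:rules}: Converse}\label{app:conv}

\subsection{Trees and their defect}

For a rule $Q$, let $\cP_Q$ be the convex hull of its p.m.f.'s $P_a$. By a \emph{tree} we mean a finite rooted tree with the following data. Each leaf has a label in $\{0,1,e,\bot\}$. Each internal node $t$ has a set $\cP_t$ of p.m.f.'s on its children, and two members $P^t_0,P^t_1\in\cP_t$. The set $\cP_t$ describes what a cheating Alice can do, and $P^t_x$ describes what an honest Alice does on input $x$. There are three kinds of internal nodes.
\begin{itemize}
\item At an \emph{Alice node}, $\cP_t$ consists of all p.m.f.'s on the children.
\item At a \emph{chance node}, $\cP_t$ has a single member.
\item At a \emph{$Q$-node}, the children $tw$ are indexed by the symbols $w$, and $\cP_t=\cP_Q$.
\end{itemize}

A protocol with resource $G_{\cR}$, in which Bob is honest, gives such a tree. Its nodes are the partial transcripts, with Bob's output appended as a last symbol that labels the leaf. A message from Alice gives an Alice node. A call gives an Alice node, at which $Q$ is chosen, followed by a $Q$-node.

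The messages and the output of Bob give chance nodes. To see this, note that Bob has no input and that the output of a call depends only on Alice's input to it. So the joint probability of a transcript and the private data of the two users is a product of two factors, one involving only Bob's coins and the transcript, and the other not involving his coins. Given the transcript, the law of his next symbol therefore depends neither on $x$ nor on Alice's strategy. Public coins, if available, also give chance nodes. At a node that has probability zero on input $x$, we choose $P^t_x\in\cP_t$ arbitrarily.

Define the payoff $\phi(0)=1/p_0=3$, $\phi(1)=1/p_1=3/2$ and $\phi(e)=\phi(\bot)=0$. The \emph{value} $V(t)\in[0,3]$ of a leaf is the payoff of its label. At an internal node it is
\[
V(t)=\max_{P\in\cP_t}\sum_cP(c)V(c),
\]
where $c$ ranges over the children of $t$. Thus $V(t)$ is the largest expected payoff that Alice can obtain from $t$. The \emph{regret} of honest play at $t$ is
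\[
\rho_x(t)=V(t)-\sum_cP^t_x(c)V(c)\ge0 .
\]

Given weights $\omega_0,\omega_1\ge0$, let $A_x(t)$ be $\omega_x$ times the probability of reaching $t$ under honest play with input $x$. Write $A=A_0+A_1$. The \emph{defect} of a leaf is
\[
D=\begin{cases}A_1&\text{if its label is }0,\\ A_0&\text{if its label is }1,\\ |A_0-A_1|&\text{if its label is }e,\\ A_0+A_1&\text{if its label is }\bot.\end{cases}
\]
At an internal node we set
\begin{equation}\label{eq:defect}
D(t)=\sum_cD(c)+A_0(t)\rho_0(t)+A_1(t)\rho_1(t).
\end{equation}

A \emph{frontier} is a set $\cF$ of nodes that meets every root-to-leaf path exactly once. For any frontier we have $\sum_{t\in\cF}A_x(t)=\omega_x$. Summing~\eqref{eq:defect} over the nodes above $\cF$ gives
\begin{equation}\label{eq:frontier}
D(\mathrm{root})=\sum_{t\in\cF}D(t)+B_0+B_1,\qquad
B_x:=\omega_xV(\mathrm{root})-\sum_{t\in\cF}A_x(t)V(t)\ \ge\ 0 .
\end{equation}

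Let $\delta(\omega_0,\omega_1)$ be the infimum of $D(\mathrm{root})$ over all trees. Apply~\eqref{eq:frontier} with $\cF$ the set of leaves. It shows that, for each tree, $D(\mathrm{root})$ is positively homogeneous in $(\omega_0,\omega_1)$ and $4$-Lipschitz in the $\ell_1$ norm. So $\delta$ is positively homogeneous and continuous. Since the subtree below a node is again a tree,
\begin{equation}\label{eq:subtree}
\delta(A_0(t),A_1(t))\le D(t)\qquad\text{for every node }t.
\end{equation}
Put
\[
Z=\{u\in(0,1):\delta(u,1)=0\}.
\]
We show that a reduction places $u$ in $Z$, and then that $Z$ is self-supporting.

\begin{lemma}\label{lem:secure}
If $u\in J$ and $E_{\fs(u)}\sa G_{\cR}$, then $u\in Z$.
\end{lemma}
\begin{proof}
Let $s=\fs(u)$. Take the tree of a protocol with standalone error $\epsilon$, and give it the weights $(u,1)$. Let $\pi_x$ be the law of the leaf in an honest run with input $x$. We bound the terms of~\eqref{eq:frontier}, with $\cF$ the set of leaves.

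In an ideal evaluation of $E_s$, the expected payoff of Bob's output is exactly $s$ for an honest Alice, and at most $s$ for any simulator. Hence $V(\mathrm{root})\le s+3\epsilon$, while the expected payoff under $\pi_x$ is at least $s-3\epsilon$. So $B_0+B_1\le12\epsilon$.

By correctness, $\pi_x$ gives probability at most $\epsilon$ to the labels $1-x$ and $\bot$ together. So the leaves not labelled $e$ have total defect at most $2\epsilon$.

Finally, consider the simulator for a Bob who follows the protocol. His view determines the leaf. In the ideal evaluation, Alice outputs $e$ only if the trusted party samples $e$, and the simulator has no other access to $x$. So the ideal probability that the leaf is $t$ and Alice outputs $e$ has the form $(1-p_xs)\mu(t)$, with $\mu$ independent of $x$. In the real run, the two outputs differ with probability at most $\epsilon$. Therefore
\[
\sum_{t\text{ labelled }e}\bigl|\pi_x(t)-(1-p_xs)\mu(t)\bigr|\le3\epsilon,\qquad x=0,1 .
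\]
Since $u(1-p_0s)=1-p_1s$, the leaves labelled $e$ have total defect at most $6\epsilon$. Altogether $D(\mathrm{root})\le20\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

The next lemma ties the value of a node to the likelihood ratio at that node. Define
\[
R(t)=A_0(t)\bigl(1-\tfrac13V(t)\bigr)-A_1(t)\bigl(1-\tfrac23V(t)\bigr).
\]

\begin{lemma}\label{lem:residual}
$|R(t)|\le D(t)$ at every node.
\end{lemma}
\begin{proof}
At leaves labelled $0$, $1$, $e$ and $\bot$, the quantity $R$ equals $A_1$, $A_0/2$, $A_0-A_1$ and $A_0-A_1$, respectively. At an internal node,
\[
R(t)=\sum_cR(c)-\tfrac13A_0(t)\rho_0(t)+\tfrac23A_1(t)\rho_1(t).
\]
The claim follows from~\eqref{eq:defect} by induction from the leaves.
\end{proof}

\subsection{Single-letterization}

\begin{lemma}\label{lem:single}
Let $u\in Z$ and $s=\fs(u)$. There are a rule $Q$, p.m.f.'s $P_0,P_1\in\cP_Q$ and numbers $V_w\in[0,3]$, one for each symbol $w$, such that:
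\begin{enumerate}
\item[(a)] $\sum_wP(w)V_w\le s$ for every $P\in\cP_Q$, with equality for $P_0$ and $P_1$;
\item[(b)] for every $w$, we have $\delta(uP_0(w),P_1(w))=0$ and
\[
uP_0(w)\bigl(1-\tfrac13V_w\bigr)=P_1(w)\bigl(1-\tfrac23V_w\bigr);
\]
\item[(c)] $V_{o_0}=3$ or $V_{o_1}=3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be the minimum of $P_a(w)$ over all rules, all actions and all $w\notin\{o_0,o_1\}$. It is positive by Lemma~\ref{lem:numbers}. Fix $0<\eta<\gamma/15$, and take a tree with weights $(u,1)$ and $D(\mathrm{root})\le\eta^2$.

\emph{Step 1: Three classes of nodes.} Call a node \emph{bad} if $D\ge\eta A$; this includes all nodes with $A=0$. A node that is not bad is \emph{low} if $V\le2$ and \emph{high} if $V>2$. By Lemma~\ref{lem:residual}, low and high nodes satisfy $|R|\le\eta A$.

At a low node, $A_0/3\le A_0(1-V/3)\le A_1+\eta A$. So $A\le4A_1+3\eta A$, which gives
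\begin{equation}\label{eq:low}
A_1\ge A/5 .
\end{equation}
At a high node, $R=A_0(1-V/3)+A_1(2V/3-1)$ is a sum of two non-negative terms, and the second is at least $A_1/3$. Hence $A_1\le3\eta A$, and so $A_0\ge A/2$. The first term is also at most $\eta A$. Thus a high node satisfies
\begin{equation}\label{eq:high}
A_1\le3\eta A,\qquad V\ge3-6\eta .
\end{equation}
The root is not bad and has $A_1\ge A/2$, so it is low.

Call a low node \emph{active} if it has a high child. An Alice node is never active, since its value is at least that of each child. A chance node is never active either. Its children of positive weight have the same ratio $A_1/A$ as the node itself, and~\eqref{eq:low} and~\eqref{eq:high} cannot both hold for one ratio. So an active node $t$ is a $Q$-node. For $w\notin\{o_0,o_1\}$ we have
\[
\frac{A_1(tw)}{A(tw)}\ge\gamma\,\frac{A_1(t)}{A(t)}\ge\frac\gamma5>3\eta .
\]
Hence a high child of $t$ must be $to_0$ or $to_1$.

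\emph{Step 2: Some active node has value close to $s$.} Let $\cF$ consist of the first node on each root-to-leaf path that is bad, active or a leaf. No high node is reached before $\cF$ or on it, so each node of $\cF$ is bad or low. By~\eqref{eq:frontier}, the sum of $A(t)$ over the bad nodes of $\cF$ is at most $\eta$. The sum over the low nodes of $\cF$ therefore lies between $1/2$ and $2$.

Consider the quantity
\[
\Phi(t)=\bigl(uA_1(t)-A_0(t)\bigr)\bigl(V(t)-s\bigr).
\]
Since $\sum_{\cF}A_0=u$ and $\sum_{\cF}A_1=1$, equation~\eqref{eq:frontier} gives
\begin{equation}\label{eq:phisum}
\sum_{t\in\cF}\Phi(t)=B_0-uB_1\le\eta^2 .
\end{equation}
At a bad node we use the bound $\Phi\ge-3A$. At a low node we use the identity
\[
\bigl(1-\tfrac13V\bigr)(uA_1-A_0)=\tfrac13(2-u)A_1(V-s)-R,
\]
which follows from the definition of $R$ and from $s=3(1-u)/(2-u)$. At such a node $1/3\le1-V/3\le1$ and $|V-s|\le2$. With~\eqref{eq:low}, we get
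\[
\Phi\ge\tfrac13A_1(V-s)^2-6|R|\ge A\Bigl(\tfrac1{15}(V-s)^2-6\eta\Bigr).
\]
Substituting both bounds in~\eqref{eq:phisum} gives
\[
\sum_{t\in\cF,\ t\text{ low}}A(t)\bigl(V(t)-s\bigr)^2\le15(\eta^2+3\eta+12\eta)\le240\eta .
\]
So some low node $t\in\cF$ has $(V(t)-s)^2\le480\eta$. A low leaf has value $0$ or $3/2$, whereas $0<s<3/2$. For all small $\eta$, the node $t$ is therefore not a leaf, and so it is active.

\emph{Step 3: Passing to the limit.} Let $\eta\to0$, choosing a tree and a node $t$ as above for each $\eta$. There are finitely many rules and the sets $\cP_Q$ are compact. So along a subsequence the rule $Q$ at $t$ is fixed, each $P^t_x$ converges to some $P_x\in\cP_Q$, and each $V(tw)$ converges to some $V_w\in[0,3]$. Also $V(t)\to s$. Step~1 and~\eqref{eq:high} give~(c).

By~\eqref{eq:low}, we have $D(t)/A_1(t)\le5\eta\to0$. Lemma~\ref{lem:residual} gives $R(t)/A_1(t)\to0$, and hence $A_0(t)/A_1(t)\to\fu(s)=u>0$. All terms in~\eqref{eq:defect} are non-negative. It follows that $\rho_x(t)\to0$ for $x=0,1$, and that $D(tw)/A_1(t)\to0$ for every $w$. The first of these limits, with the definition of $V(t)$, gives~(a).

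Finally, $(A_0(tw),A_1(tw))/A_1(t)$ converges to $(uP_0(w),P_1(w))$. Apply~\eqref{eq:subtree} and Lemma~\ref{lem:residual} at $tw$, divide by $A_1(t)$, and use the homogeneity and continuity of $\delta$. This gives~(b).
\end{proof}

\subsection{The limiting call applies a rule}

\begin{proof}[\textbf{Proof of part $(ii)$ of Theorem~\ref{thm:rules}}]
By Lemma~\ref{lem:secure}, it suffices to show that $Z$ is a self-supporting subset of $J$. Take any $u\in Z$, let $s=\fs(u)<3/2$, and apply Lemma~\ref{lem:single}. The numerical bounds below come from Lemma~\ref{lem:numbers}.

If $V_{o_1}=3$, then~(a), applied to an action of type $1$, gives $s\ge3(0.663)>3/2$. This is impossible, so $V_{o_0}=3$ by~(c). The equation in~(b) for $w=o_0$ now gives $P_1(o_0)=0$. Hence $P_1$ is a mixture of actions of type $1$ only, and $P_1(w)>0$ for all $w\ne o_0$.

For $w\ne o_0$, put $u_w=uP_0(w)/P_1(w)\ge0$. By~(b), we have $\delta(u_w,1)=0$ and $u_w(1-V_w/3)=1-2V_w/3$. The left-hand side of the last equation is non-negative, so
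\begin{equation}\label{eq:children}
V_w\le\tfrac32,\qquad V_w=\fs(u_w),\qquad u_w\in Z\cup\{0,1\}\qquad(w\ne o_0).
\end{equation}
Apply the inequality in~(a) to an action of type $0$, and the equality to $P_1$. This gives
\[
0.995+0.65\,V_{e_1}\ \le\ s\ \le\ \tfrac23V_{o_1}+0.33\,V_{e_1}+0.007\cdot\tfrac32 .
\]
Comparing the two ends, we obtain
\[
0.32\,V_{e_1}+\tfrac23\bigl(\tfrac32-V_{o_1}\bigr)\le0.0155 .
\]
Both terms on the left are non-negative. Consequently
\begin{equation}\label{eq:ranges}
V_{e_1}\le0.05,\qquad V_{o_1}\ge1.47,\qquad 0.995\le s\le1.03 .
\end{equation}

Since $u\in Z$ was arbitrary, the last bound shows that $\fs(Z)\subseteq[0.995,\,1.03]$. By~\eqref{eq:children} and~\eqref{eq:ranges}, neither $u_{e_1}$ nor $u_{o_1}$ lies in $Z$. As $\fs(1)=0$ and $\fs(0)=3/2$, we conclude that
\[
u_{e_1}=1,\qquad u_{o_1}=0 .
\]
The second equality says that $P_0(o_1)=0$. So $P_0$ is a mixture of actions of type $0$ only. Let $\theta_v$ be the total weight of the actions $(v,m)$ in this mixture, and put $\lambda_v=u\theta_v/q_0^v$ for $v\le5$. From the table in Section~\ref{sec:resource},
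\[
\sum_v\lambda_v=u_{e_1}=1,\qquad \sum_v\lambda_vq^v_0=u,\qquad \sum_v\lambda_vq^v_k=u_{d_k}\quad(k=1,2,3).
\]
Hence $(u,u_{d_1},u_{d_2},u_{d_3})=\sum_v\lambda_vq^v$ is a point of $Q$. Its coordinates lie in $J\subseteq(0,1)$, so by~\eqref{eq:children} its premises lie in $Z$. Thus $Z$ is a self-supporting subset of $J$, and $Z\subseteq W(\cR)$.
\end{proof}

\end{document}
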